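\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\cp}{cap}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\inte}{int}

\begin{document}
\title{Riesz energy problems with convex external fields\\ and the shape of the equilibrium support}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study Riesz $s$-equilibrium measures in $\R^d$ for convex external fields $Q$ without any symmetry, in the Newton case $s=d-2$ and for $d-1\le s<d$. We prove that the support is always connected. If $Q$ is smooth with positive definite Hessian, the support is diffeomorphic to a closed ball, its boundary has no singular points, and the density is comparable to an explicit power of the distance to the boundary. This extends to all dimensions the classical fact that a convex field on the line has a single interval as support. The same method extends the theorem of Lewy and Stampacchia on concave obstacles from the plane to all dimensions. The main tool is a superharmonicity property of the second eigenvalue of the Hessian of a Riesz potential.
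\end{abstract}

\section{Introduction}

The subject of this paper is the support of weighted Riesz equilibrium measures in $\R^d$, $d\ge2$. For $0<s<d$, the potential and the energy of a measure $\sigma$ are
$$
U^\sigma(x)=\int\frac{d\sigma(z)}{|x-z|^s},\qquad I(\sigma)=\int U^\sigma\,d\sigma ,
$$
and the equilibrium measure $\mu_Q$ in an external field $Q$ is the probability measure that minimizes $I_Q(\sigma)=I(\sigma)+2\int Q\,d\sigma$. Once its support $S_{\mu_Q}$ is known, $\mu_Q$ solves a linear integral equation. Finding the support is thus the central difficulty.

For the logarithmic kernel on the real line, the basic result goes back to Mhaskar and Saff: if $Q$ is convex, then $S_{\mu_Q}$ is an interval, see \cite[Section IV.1]{ST}. In the plane, the corresponding statement belongs to the theory of the obstacle problem. Lewy and Stampacchia \cite{LS} proved that the coincidence set of an analytic, strictly concave obstacle in a convex planar domain is a simply connected domain bounded by an analytic Jordan curve. See \cite{Ki} for obstacles of finite smoothness, and \cite[Section 1.5]{LeS} for the role of this theorem in the study of planar Coulomb gases. These arguments rest on plane topology and complex analysis.

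In higher dimensions, the support has been determined mostly for radial or quadratic fields, see e.g.\ \cite{Lo,Bi,CSW}. Dragnev, Orive, Saff and Wielonsky \cite{DOSW} gave general conditions for the existence of $\mu_Q$ and the compactness of its support. They identified the support for the field of an attractive point charge, which already required explicit balayage formulas. For the obstacle problem, star-shapedness is known under additional conditions on the obstacle \cite{Sa}. The local theory of free boundaries \cite{C1,CSS,BFR} describes regular and singular boundary points, but it gives no information on the number of components, and singular points do occur for subharmonic fields \cite{Sc}. Accordingly, regularity of the equilibrium measure and of its support is taken as a hypothesis in the study of Riesz gases, see e.g.\ \cite{Se,PS}. To our knowledge, it was not known whether a smooth, uniformly convex field has a connected support, or a nonsingular one, even for the Newton kernel in $\R^3$.

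Here we prove both properties in every dimension, for $s=d-2$ and for $d-1\le s<d$. Our method does not reach the range $d-2<s<d-1$, see Remark \ref{rem:gap}. We show that, off the support, the Hessian of $U^{\mu_Q}$ has exactly one positive eigenvalue. This forces $-\nabla U^{\mu_Q}$ to map all of $\R^d$ into $\nabla Q(S_{\mu_Q})$, which leaves no room for a singular point. The topology of the support then cannot change while $Q$ is deformed into a quadratic field.

Several ideas are borrowed. The gradient map is the tool of \cite{LS,Ki} in the plane. Harmonic functions whose Hessian has one positive eigenvalue were studied by Lewy \cite{Le} and by Gleason and Wolff \cite{GW}, who proved that the logarithm of the modulus of the Hessian determinant is superharmonic. Kulczycki \cite{Ku}, and Li and Shi \cite{LiS}, carried this signature along a deformation in a slit domain to prove the concavity of the torsion function of $(-\Delta)^{1/2}$; we follow their continuity scheme. Our computation at a touching point is in the spirit of the constant rank theorems \cite{CF,KL}. What we add is a sharp inequality for the second eigenvalue itself, valid also for Riesz kernels. Its boundary values are controlled by $D^2Q$ alone, so the resulting bound survives a possible degeneration of the free boundary.

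The paper is arranged as follows. The main results are stated and discussed in Section \ref{main}. Section \ref{aux} contains the eigenvalue inequality, the analysis near the boundary of the support, and the study of the gradient map. Two particular fields are examined in Section \ref{examples}, and the theorems are proved in Section \ref{proofs}.

\section{Convex external fields and main results}\label{main}

We assume throughout that $d\ge2$ and
\begin{equation}\label{range}
s=d-2>0\qquad\text{or}\qquad d-1\le s<d ,
\end{equation}
and we put $\alpha=d-s$, so that $\alpha=2$ or $0<\alpha\le1$. The capacity $\cp(K)$ of a compact set is the reciprocal of the least energy of a probability measure on $K$, and q.e.\ means outside a set of capacity zero.

By a \emph{convex field} we mean a function $Q:\R^d\to(-\infty,+\infty]$ such that
\begin{itemize}
\item $Q$ is convex and lower semicontinuous,
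\item $Q$ is finite on a set of positive capacity,
\item $Q(x)\to+\infty$ as $|x|\to+\infty$.
\end{itemize}
Problems on a closed convex conductor are included, by setting $Q=+\infty$ outside of it. The measure $\mu_Q$ exists, has compact support and finite energy, and is characterized by the Frostman inequalities
\begin{align}
U^{\mu_Q}+Q&\ge F_Q\quad\text{q.e.\ on }\R^d,\label{F1}\\
U^{\mu_Q}+Q&\le F_Q\quad\text{on }S_{\mu_Q},\label{F2}
\end{align}
where $F_Q=I(\mu_Q)+\int Q\,d\mu_Q$, see \cite[Section 2]{DOSW}.

Our first theorem needs neither smoothness nor strict convexity.

\begin{theorem}\label{thm:conn}
Assume \eqref{range}. For every convex field $Q$, the support $S_{\mu_Q}$ is connected.
\end{theorem}

Let $\QQ$ be the class of convex fields $Q\in C^\infty(\R^d)$ whose Hessian is positive definite at every point. For such fields $\nabla Q$ is a diffeomorphism onto an open set, and much more can be said.

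\begin{theorem}\label{thm:smooth}
Assume \eqref{range}. Let $Q\in\QQ$, $S=S_{\mu_Q}$ and $\delta(x)=\dist(x,\partial S)$.
\begin{itemize}
\item[(i)] $S$ has a $C^\infty$ boundary and is diffeomorphic to the closed unit ball.
\item[(ii)] $\mu_Q$ has a density $\mu_Q'$ and, for some $C>0$,
\begin{align*}
C^{-1}\delta^{1-\alpha/2}&\le\mu_Q'\le C\delta^{1-\alpha/2}&&\text{in }\inte S,\\
C^{-1}\delta^{1+\alpha/2}&\le U^{\mu_Q}+Q-F_Q\le C\delta^{1+\alpha/2}&&\text{in }\{\delta\le1\}\setminus S .
\end{align*}
Equality in \eqref{F1} holds only on $S$.
\item[(iii)] In $\R^d\setminus S$, the Hessian of $U^{\mu_Q}$ has one positive and $d-1$ negative eigenvalues. The map
$$\Phi=(\nabla Q)^{-1}\circ(-\nabla U^{\mu_Q})$$
is a well defined retraction of $\R^d$ onto $S$. It maps $\R^d\setminus S$ diffeomorphically onto $\inte S\setminus\{x_Q\}$, where $x_Q$ is the minimum point of $Q$.
\item[(iv)] If $D^2Q\ge\kappa I$ on $S$, with $\kappa>0$, then $\cp(S)\le(s/\kappa)^{s/(s+2)}$.
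\end{itemize}
\end{theorem}

\begin{remark}
Assertions (i) and (ii) are the $d$-dimensional form of what is called the one-cut regular case on the line. The support need not be convex, see Section \ref{sec:poly}. For $s=d-2$ the bound in (iv) is attained by $Q(x)=\kappa|x|^2/2$, whose support is the ball of radius $(s/\kappa)^{1/d}$.
\end{remark}

\begin{remark}\label{rem:gap}
Some restriction on $s$ is needed in Theorem \ref{thm:smooth}, since for $s=d-4$ the support in the field $|x|^2$ is a sphere \cite{CSW}. We do not know whether our theorems hold for $d-2<s<d-1$. There the number $a$ of Section \ref{sec:eig} is negative, and the proof of Proposition \ref{prop:super} breaks down. The threshold $s=d-1$ also appears for the Brunn--Minkowski inequality for Riesz capacity, which is proved above it and conjectured below it in \cite{CL}.
\end{remark}

The last result is the counterpart for Green potentials, that is, the theorem of Lewy and Stampacchia in higher dimensions. Regular points are defined in Section \ref{sec:obst}.

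\begin{theorem}\label{thm:LS}
Let $\Omega\subset\R^d$, $d\ge3$, be a bounded convex domain. Let $\psi\in C^\infty(\Omega)$ have negative definite Hessian, and assume that $\sup\psi>0$ and that $\{\psi\ge0\}$ is compact. Let $U$ be the least nonnegative superharmonic function in $\Omega$ with $U\ge\psi$. Then the coincidence set $\{U=\psi\}$ is diffeomorphic to the closed unit ball, and its boundary is a $C^\infty$ hypersurface consisting of regular points.
\end{theorem}

\section{Auxiliary results}\label{aux}

From now on we write
$$\beta=\frac\alpha2,\qquad\gamma=\frac{s}{s+2}.$$
The eigenvalues of a symmetric matrix are ordered as $\lambda_1\ge\lambda_2\ge\cdots$. By the min-max principle, $\lambda_2\le-\kappa$ as soon as the quadratic form is at most $-\kappa|v|^2$ on some hyperplane.

\subsection{The second eigenvalue of the Hessian of a potential}\label{sec:eig}

We consider potentials in a space $E=\R^m$, chosen as follows.
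\begin{itemize}
\item If $\alpha=2$, then $m=d$, $X=x$, $a=0$ and $L=\Delta$. Terms involving $y$ below are to be omitted.
\item If $\alpha\le1$, then $m=d+1$, $X=(x,y)$, $\R^d=\{y=0\}$, $a=1-\alpha$ and $L=\Delta+(a/y)\partial_y$.
\end{itemize}
In both cases $a\ge0$ and $m+a=s+2$. Let $\mu$ be a positive measure with compact support in $\R^d$, and set
$$U(X)=U^\mu(X)=\int\frac{d\mu(z)}{|X-z|^s},\qquad N(X)=s\int\frac{d\mu(z)}{|X-z|^{s+2}},\qquad X\in E .$$
We write $D^2U$ for the Hessian in $E$ and $D_x^2U$ for its $d\times d$ block. The Hessian of $|X|^{-s}$ is $s(s+2)|X|^{-s-4}X\otimes X-s|X|^{-s-2}I$. Hence, in $E\setminus S_\mu$,
\begin{equation}\label{basic}
D^2U\ge-NI,\qquad\Delta U=aN,\qquad U_y=-yN,\qquad\Delta_xU=(2-\alpha)N .
\end{equation}
In particular $LU=0$. Our main object is the continuous function
$$\ell=-\lambda_2(D^2U)\le N .$$

\begin{lemma}\label{lem:alg}
Let $J$ be a finite set of indices containing $1$. Let $g_i<0$ for $i\in J\setminus\{1\}$, and assume $T=\sum_{i\in J}g_i>0$. Then every symmetric matrix $(B_{ik})_{i,k\in J}$ satisfies
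$$\sum_{i,k\in J}\frac{B_{ik}^2}{g_i}\le\frac{(\tr B)^2}{T}.$$
\end{lemma}

\begin{proof}
We have $g_1=T+\sum_{i\ne1}|g_i|$. So $1/g_i+1/g_k<0$ for $i\ne k$, and the off-diagonal terms have a nonpositive sum. Since $B_{11}=\tr B-\sum_{i\ne1}B_{ii}$, the Cauchy--Schwarz inequality gives $B_{11}^2/g_1\le(\tr B)^2/T+\sum_{i\ne1}B_{ii}^2/|g_i|$.
\end{proof}

The next result says that $\ell^\gamma$ is $L$-superharmonic, in the viscosity sense, where $\ell>0$. The exponent cannot be increased, since $\ell=s|X|^{-s-2}$ for a unit mass at the origin.

\begin{proposition}\label{prop:super}
Let $X_0\in E\setminus S_\mu$, with $y\ne0$ if $\alpha\le1$, and assume $\ell(X_0)>0$. If $f$ is of class $C^2$, $f\le\ell^\gamma$ near $X_0$ and $f(X_0)=\ell(X_0)^\gamma$, then $Lf(X_0)\le0$. For $\alpha=2$ this holds for every function $U$ harmonic near $X_0$.
\end{proposition}

\begin{proof}
Put $h=f^{1/\gamma}$. As $1-\gamma=2/(s+2)$, we have to show that
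\begin{equation}\label{goal}
Lh\le\frac{2|\nabla h|^2}{(s+2)h}\qquad\text{at }X_0 .
\end{equation}
The matrix $G=D^2U+hI$ satisfies $\lambda_2(G)\le0$ near $X_0$, with equality at $X_0$. By \eqref{basic}, its trace at $X_0$ is
$$T=b+(s+2)h>0,\qquad\text{where }b=a(N-h)\ge0 .$$
Choose an orthonormal basis $e_1,\dots,e_m$ of eigenvectors of $G(X_0)$, with eigenvalues $g_1>0=g_2\ge\dots\ge g_m$. Then $g_1\ge T$. Indices on $U$, $N$, $h$ denote derivatives along these fixed vectors. Let $J=\{i:g_i\ne0\}$.

Near $X_0$ the block $G_{JJ}$ is invertible and has a positive eigenvalue. Since $G$ has only one, the Schur complement of this block is negative semidefinite. That is, for every $v\in\ker G(X_0)$,
$$v\cdot Gv-(Gv)_J\cdot G_{JJ}^{-1}(Gv)_J\le0\qquad\text{near }X_0 ,$$
with equality at $X_0$. The gradient of the left-hand side vanishes at $X_0$. By polarization, $\nabla G_{2k}(X_0)=0$ for $k\notin J$, which means that
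\begin{equation}\label{first}
U_{2ki}=-\delta_{2k}h_i\qquad\text{for }k\notin J,\ 1\le i\le m .
\end{equation}
The Laplacian of the left-hand side is nonpositive at $X_0$. For $v=e_2$, together with \eqref{first}, this gives
$$\Delta G_{22}\le2\sum_{i\in J}\sum_{k=1}^m\frac{U_{2ik}^2}{g_i}
=2\sum_{i,k\in J}\frac{U_{2ik}^2}{g_i}+2\sum_{i\in J}\frac{h_i^2}{g_i}.$$
By \eqref{first} again, $\sum_{i\in J}U_{2ii}=\Delta U_2+h_2=aN_2+h_2$. Lemma \ref{lem:alg} now yields
\begin{equation}\label{second}
aN_{22}+\Delta h\le\frac{2(h_2+aN_2)^2}{T}+\frac{2h_1^2}{T}.
\end{equation}
If $a=0$, this implies \eqref{goal}, and only the harmonicity of $U$ has been used.

If $a>0$, let $\zeta$ be the $y$-component of $e_2$ and $\eta=\zeta/y$. We differentiate $yN=-U_y$ once and twice along $e_2$. Using $D^2U\,e_2=-he_2$ and \eqref{first}, we find at $X_0$
$$\zeta N+yN_2=h\zeta,\qquad2\zeta N_2+yN_{22}=h_y .$$
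Thus $aN_2=-b\eta$ and $aN_{22}=ah_y/y+2b\eta^2$, and \eqref{second} becomes
$$Lh+2b\eta^2\le\frac{2(h_2-b\eta)^2}{(s+2)h+b}+\frac{2h_1^2}{T}
\le\frac{2h_2^2}{(s+2)h}+2b\eta^2+\frac{2h_1^2}{(s+2)h}.$$
The last step uses the Cauchy--Schwarz inequality and $b\ge0$. This proves \eqref{goal}.
\end{proof}

\begin{corollary}\label{cor:min}
Let $K\subset\R^d$ be a compact set containing $S_\mu$. Assume that $\ell>0$ in $E\setminus K$ and that $\liminf\ell(X)\ge\kappa>0$ as $\dist(X,K)\to0$. If $\nu$ is a positive measure on $K$ with $U^\nu\le1$, then
$$\ell^\gamma\ge\kappa^\gamma U^\nu\qquad\text{in }E\setminus K .$$
\end{corollary}

\begin{proof}
The function $w=\ell^\gamma-\kappa^\gamma U^\nu$ has nonnegative lower limits at $K$ and at infinity. Suppose it is negative somewhere. For $R$ large and then $\eps>0$ small, $w-\eps(|X|^2+|y|^\alpha)$ attains its minimum over $\{|X|\le R\}\setminus K$ at a point $X_0$ with $|X_0|<R$. Since $L|X|^2>0$ and $L|y|^\alpha=0$, this contradicts Proposition \ref{prop:super}, unless $\alpha\le1$ and $X_0=(x_0,0)$.

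In that case, note that $\lambda_1(D^2U)>0$ because $\Delta U\ge0$ and $\ell>0$. So $\lambda_1$ is simple, hence smooth near $X_0$. The sum $\lambda_1+\lambda_2$ is semiconvex, being the maximum of the traces of $D^2U$ on two-dimensional subspaces. Thus $\ell$ is semiconcave. As $\ell$ and $U^\nu$ are even in $y$, we get $w(x_0,y)\le w(x_0,0)+Cy^2$. The term $-\eps|y|^\alpha$ then prevents a minimum at $X_0$.
\end{proof}

\subsection{The obstacle problem and stability of regular boundaries}\label{sec:obst}

Fix $Q_0,Q_1\in\QQ$ and let $Q_\tau=(1-\tau)Q_0+\tau Q_1$, $0\le\tau\le1$. For $Q=Q_\tau$ we put
$$U=U^{\mu_Q},\qquad u=U+Q-F_Q\ \text{ on }\R^d,\qquad K=\{u=0\},\qquad\delta=\dist(\cdot,\partial K),$$
and we add the index $\tau$ when needed. Constants do not depend on $\tau$. The numbers $F_Q=I_Q(\mu_Q)-\int Q\,d\mu_Q$ are bounded, so the sets $\{Q\le F_Q\}\supset K$ lie in a fixed ball. On that ball $D^2Q_\tau\ge\kappa_0I$ for some $\kappa_0>0$.

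The potential $U$ is continuous, $u\ge0$, $S_{\mu_Q}\subset K$, and $U$ solves the obstacle problem
$$\min\{(-\Delta)^\beta U,\ U-\varphi\}=0\ \text{ in }\R^d,\qquad U(\infty)=0,$$
with $\varphi=F_Q-Q$, see \cite[Chapter 2]{Se}. Since $U>0$, we may multiply $\varphi$ by a fixed cutoff function, equal to $1$ near the above ball, without changing $U$ or $K$. The obstacles are then bounded in every $C^k(\R^d)$, and $\Delta\varphi\le-d\kappa_0$ on $\{\varphi>0\}$. We use the following known facts.
\begin{itemize}
\item[\textbf{P1)}] $U$ is bounded in $C^{1,\beta}(\R^d)$, and $D^2_xU\ge-CI$ in $\R^d$.
\item[\textbf{P2)}] Every $x_0\in\partial K$ is either \emph{regular}, which means that
$$u(x_0+x)=c\,(x\cdot n)_+^{1+\beta}+o(|x|^{1+\beta})$$
with $c=c(x_0)>0$ and a unit vector $n=n(x_0)$, or \emph{singular}, which means that $r_j^{-2}u(x_0+r_jx)\to\frac12x\cdot Ax$ locally uniformly, for some $r_j\to0$ and some symmetric matrix $A\ge0$, $A\ne0$.
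\item[\textbf{P3)}] For each $c_0>0$ there are $\eps,r_0,\theta>0$ with the following property. Let $x_0\in\partial K$ and $r\le r_0$, and assume that
$$|u(x_0+x)-c\,(x\cdot n)_+^{1+\beta}|\le\eps r^{1+\beta}\qquad\text{for }|x|\le r,$$
with some $c\ge c_0$ and $|n|=1$. Then $x_0$ is regular, $c(x_0)\ge\theta$, and in $B(x_0,\theta r)$ the set $K$ is the region on one side of a $C^{1,\theta}$ graph, whose norm is bounded in terms of $c_0$ and $r$.
\item[\textbf{P4)}] In a smaller ball, this graph is $C^\infty$, and $\nabla u/\delta^\beta$ is Lipschitz continuous outside $K$, up to $\partial K$. If $\alpha=2$, then $u$ is $C^3$ there. The radius of the ball and the corresponding norms are controlled by $c_0$ and $r$.
\end{itemize}
For $\alpha=2$, see \cite{C1,C2,Bl,Mo} for P1--P3 and \cite{KN} for P4; compare \cite{SS}. For $\alpha<2$, P1 is in \cite{Si} and \cite[Corollary 1.5]{FRS}. Property P2 combines \cite{CSS} with the main result of \cite{BFR} on superharmonic obstacles. Property P3 is \cite[Theorem 2.2]{FRS}, applied to a fixed multiple of $r^{-1-\beta}(U-\varphi)(x_0+rx)$, whose growth and almost convexity follow from P1. Finally, P4 is \cite[Theorems 1.1--1.4]{AR}, the last two being applied to the first derivatives of $U-\varphi$; see also \cite[Appendix B]{RoS} for the dependence of the constants.

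We say that $\partial K$ is regular if all of its points are.

\begin{lemma}\label{lem:stab}
Assume that $\partial K_{\tau_0}$ is regular. For $\tau$ in a neighborhood of $\tau_0$, the boundary $\partial K_\tau$ is regular and $C^\infty$, it has interior and exterior tangent balls of a fixed radius, and $K_\tau$ is diffeomorphic to $K_{\tau_0}$. For $x_0\in\partial K_\tau$ and $|x|\le1$,
\begin{equation}\label{expand}
|u_\tau(x_0+x)-c\,(x\cdot n)_+^{1+\beta}|\le C|x|^{2+\beta},\qquad C^{-1}\le c\le C,
\end{equation}
where $n$ is the outer normal at $x_0$. Moreover $K_\tau\to K_{\tau_0}$ in the Hausdorff metric as $\tau\to\tau_0$.
\end{lemma}

\begin{proof}
By \cite[Proposition 3.10]{DOSW}, $F_{Q_\tau}$ and $U_\tau$ depend continuously on $\tau\in[0,1]$, the latter in the uniform norm. Together with P1, this shows that
\begin{equation}\label{cont}
\tau\mapsto U_\tau\text{ is continuous in }C^1(\R^d),\quad\text{and }\tau\mapsto\mu_{Q_\tau}\text{ is weakly continuous.}
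\end{equation}
Off $K$ we have $\Delta_xu\ge\Delta Q>0$ by \eqref{basic}. The maximum principle, applied to $u(x)-c|x-x_1|^2$ in $B(x_1,r)\setminus K$ with a small $c>0$, gives
$$\sup_{B(x_1,r)}u_\tau\ge cr^2,\qquad r\le1,$$
for $x_1$ in a bounded part of the closure of $\R^d\setminus K_\tau$. Hence every compact subset of $\inte K_{\tau_0}$ lies in $\inte K_\tau$ when $\tau$ is close to $\tau_0$. Likewise, every compact set disjoint from $K_{\tau_0}$ is disjoint from $K_\tau$. By P3 and P4, $K_{\tau_0}$ is the closure of a smooth open set. It follows that $K_\tau\to K_{\tau_0}$ and $\partial K_\tau\to\partial K_{\tau_0}$.

At each point of $\partial K_{\tau_0}$, the hypothesis of P3 holds with $\eps/2$ for some $r$. It then holds with $\eps$ at all nearby points of $\partial K_\tau$, for $\tau$ near $\tau_0$. By compactness, P3 and P4 apply on all of $\partial K_\tau$ with uniform constants. The local graphs thus converge in $C^1$. So $\partial K_\tau$ is a small smooth normal graph over $\partial K_{\tau_0}$, and $K_\tau$ is diffeomorphic to $K_{\tau_0}$.

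Integrating $\nabla u$ along normals and using P4, we get
$$u(z+tn(z))=c(z)t^{1+\beta}+O(t^{2+\beta}),\qquad z\in\partial K_\tau,\quad t\to0^+,$$
with $c(z)$ Lipschitz. As $\dist(x_0+x,K_\tau)=(x\cdot n)_++O(|x|^2)$, we obtain \eqref{expand}.
\end{proof}

\subsection{The Hessian near a regular boundary}

For $\alpha\le1$ we need some properties of $L$. If $g$ is bounded on $\R^d$, its Poisson integral
$$\mathcal Pg(X)=c_{d,\alpha}\,y^\alpha\int\frac{g(z)\,dz}{|X-z|^{d+\alpha}},\qquad y>0,\qquad\mathcal P1=1,$$
solves $L\mathcal Pg=0$ and tends to $g$ at the points of continuity of $g$ \cite{CS}. Next, let $Lv=0$ and $|v|\le1$ in the upper half $B_1^+$ of the unit ball of $E$. Assume that either (D) $v$ vanishes continuously on $\{y=0\}$, or (N) $v$ extends to a smooth function, even in $y$. Then all derivatives of $v$ in $x$ are bounded in $B_{1/2}^+$ by constants independent of $v$, see \cite[Section 2]{CSS} (in case (D), use odd reflection). Integrating the identity $(y^av_y)_y=-y^a\Delta_xv$, for $v$ and for its $x$-derivatives, we get in $B_{1/4}^+$
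\begin{align}
&v=b(x)y^\alpha+O(y^{2+\alpha}),\quad\|b\|_{C^2}\le C,&&\text{in case (D)},\label{D}\\
&|v_y|\le Cy,\quad|D^2v|\le C,&&\text{in case (N)}.\label{N}
\end{align}

\begin{lemma}\label{lem:edge}
In the situation of Lemma \ref{lem:stab}, let $D^2Q_\tau\ge\kappa I$ on $K_\tau$. Then
$$\ell_\tau(X)\ge\kappa-o(1)\qquad\text{as }\dist(X,K_\tau)\to0,\quad X\in E\setminus K_\tau,$$
uniformly for $\tau$ near $\tau_0$.
\end{lemma}

\begin{proof}
Let $\alpha=2$. Since $\nabla u=0$ on $\partial K$, the exterior boundary value of $D^2u$ vanishes on the tangent hyperplane. On this hyperplane $D^2U=-D^2Q\le-\kappa I$, and the claim follows from the $C^3$ bound in P4.

Now let $\alpha\le1$. By symmetry we may take $y\ge0$.

\medskip\noindent\emph{Step 1: expansion at the edge.} Place a point of $\partial K$ at the origin, with $c$ and $n$ as in \eqref{expand}. Put $t=x\cdot n$, $r=(t^2+y^2)^{1/2}$ and $\rho=r+t$. The model solution of \cite{CSS} is
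$$W=\frac{\rho^\beta(t-\beta r)}{2^\beta(1-\beta)} .$$
It equals $t_+^{1+\beta}$ on $\R^d$, and it is smooth and even in $y$ off $\{t\le0,\,y=0\}$. Differentiation gives $LW=0$ and
\begin{equation}\label{W}
W_t=c_1\rho^\beta,\qquad W_y=-c_2\,y\rho^{\beta-1},\qquad c_1,c_2>0 .
\end{equation}
Let $p$ be the Taylor polynomial of degree two of $F_Q-Q$ at $0$, and set
$$P=p(x)-\frac{\Delta p}{2(1+a)}\,y^2,\qquad R=U-P-cW .$$
Then $LR=0$, and $|R(x,0)|\le C|x|^{2+\beta}$ for $|x|\le1$ by \eqref{expand}. We claim that
\begin{equation}\label{R}
|R(X)|\le C|X|^{2+\beta}\qquad\text{in }B_{1/4}^+ .
\end{equation}
Let $g=R(\cdot,0)$ in the unit ball and $g=0$ elsewhere. For $|z|\ge2|X|$,
$$|X-z|^{-d-\alpha}=|z|^{-d-\alpha}+(d+\alpha)(x\cdot z)|z|^{-d-\alpha-2}+O(|X|^2|z|^{-d-\alpha-2}).$$
The error term contributes $O(|X|^{2+\beta})$ to $\mathcal Pg(X)$. So does the region $|z|<2|X|$, both for the true kernel and for the two main terms, since $\beta<1$. Applying \eqref{D} to $R-\mathcal Pg$, we conclude that
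$$R(X)=y^\alpha(b_0+b_1\cdot x)+O(|X|^{2+\beta}).$$
Suppose $(b_0,b_1)\ne0$. Take $k=\alpha$ if $b_0\ne0$, and $k=1+\alpha$ otherwise. As $\eps\to0$, the functions $\eps^{-k}R(\eps X)$ converge locally uniformly to $b_0y^\alpha$ or $(b_1\cdot x)y^\alpha$, respectively. They satisfy (N) in the ball of radius $1/2$ about $(n,0)$, so by \eqref{N} their limit is $O(y^2)$ near that point. This is a contradiction, and \eqref{R} follows.

\medskip\noindent\emph{Step 2: points near the edge.} Let $X\notin K$ be close to $\partial K$, and take the nearest point of $\partial K$ as origin. Then $X=(tn,y)$ and $|X|=r$. Consider unit vectors $v$ in the hyperplane
$$V=\{v\in E:\ v\cdot\nabla\rho(X)=0\},$$
and denote by $\zeta$ the $y$-component of $v$. By \eqref{W} and the definition of $P$,
\begin{equation}\label{WP}
v\cdot D^2W\,v=-c_2\rho^{\beta-1}\zeta^2\le-c_2(2r)^{\beta-1}\zeta^2,\qquad v\cdot D^2P\,v\le-\kappa+C\zeta^2 .
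\end{equation}
Let us show that
\begin{equation}\label{D2R}
|v\cdot D^2R(X)\,v|\le Cr^\beta .
\end{equation}
If $y\ge r/20$, this follows from \eqref{R} and interior estimates. If $y<r/20$ and $t>0$, it follows from \eqref{R} and \eqref{N}, used in the half ball $B^+$ of radius $r/2$ about $(tn,0)$.

It remains to treat $0<y<r/20$ and $t<0$. The flat part of $B^+$ then lies in $K$, and there $R$ equals $q=F_Q-Q-p$. Let $\tilde q$ be $q$ times a cutoff function at scale $r$, equal to $1$ on the flat part. Then $|D_x^k\mathcal P\tilde q|\le Cr^{3-k}$ for $k\le2$, and $R-\mathcal P\tilde q$ satisfies (D) in $B^+$. Hence $|D_x^kR|\le Cr^{2+\beta-k}$, $k\le2$, in the concentric half ball of radius $r/4$. Interior estimates in $B(X,y/2)$, for $R$ and for $\nabla_xR$, give at $X$
$$|D_x^2R|\le Cr^\beta,\qquad|\nabla_xR_y|\le Cr^\beta\,\frac ry,\qquad|R_{yy}|\le Cr^\beta\,\frac{r^2}{y^2}.$$
The equation of $V$ reads $\rho\,(v\cdot n)+y\zeta=0$, and $\rho=y^2/(r-t)\le y^2/r$. So $|\zeta|\le y/r$, and \eqref{D2R} follows.

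For small $r$, the contribution of $cW$ in \eqref{WP} absorbs $C\zeta^2$. Thus $v\cdot D^2U\,v\le-\kappa+Cr^\beta$ for all unit $v\in V$, that is,
$$\ell(X)\ge\kappa-C\dist(X,\partial K)^\beta .$$

\medskip\noindent\emph{Step 3: the remaining points.} Fix a small $r_1>0$. If $\dist(X,\partial K)\ge r_1$ and $\dist(X,K)<r_1/2$, then $x\in K$, $\delta(x)\ge r_1/2$ and $y=\dist(X,K)$. The function $U$ is the Poisson integral of its trace, which is bounded and equals $F_Q-Q$ in $B(x,r_1/2)$. Hence $D_x^2U(x,y)\to-D^2Q(x)$ as $y\to0$, uniformly in such $x$ and in $\tau$. Using the hyperplane $\R^d$, we get $\ell\ge\kappa-o(1)$ at these points. Since $r_1$ is arbitrary, the lemma follows.
\end{proof}

\subsection{The gradient map}

In this subsection gradients are taken in $\R^d$. Let $x\in\R^d\setminus K$ and $\ell(x)>0$. By interlacing of eigenvalues, and since $\Delta_xU\ge0$,
\begin{equation}\label{sign}
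\lambda_2(D_x^2U(x))\le-\ell(x),\qquad\lambda_1(D_x^2U(x))\ge\ell(x).
\end{equation}

\begin{lemma}\label{lem:degree}
If $\ell>0$ in $\R^d\setminus K$, then $-\nabla U$ is a diffeomorphism of $\R^d\setminus K$ onto $\nabla Q(\inte K)\setminus\{0\}$. In particular,
\begin{equation}\label{image}
-\nabla U(\R^d)\subset\nabla Q(K).
\end{equation}
\end{lemma}

\begin{proof}
The map $-\nabla U$ is continuous and equals $\nabla Q$ on $K$. Its Jacobian is positive in $\inte K$, and negative outside $K$ by \eqref{sign}. At infinity $-\nabla U=s|x|^{-s-2}(x+O(1))$. So its degree at $p$, on a sufficiently large ball, is $0$ for $p\ne0$ and $1$ for $p=0$. Counting preimages with their signs, we get for $p\notin\nabla Q(\partial K)$
\begin{equation}\label{count}
\#\{x\notin K:-\nabla U(x)=p\}=\mathbf 1_{\nabla Q(K)}(p)-\mathbf 1_{\{0\}}(p).
\end{equation}
This proves \eqref{image}. The image of $\R^d\setminus K$ is open, so it lies in $\inte\nabla Q(K)=\nabla Q(\inte K)$. Bijectivity now follows from \eqref{count}.
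\end{proof}

\begin{lemma}\label{lem:nosing}
Let $x_0\in\partial K$. Assume that for all $x\notin K$ near $x_0$ we have $-\nabla U(x)\in\nabla Q(K)$ and $\ell(x)\ge c>0$. Then $x_0$ is regular.
\end{lemma}

\begin{proof}
Suppose that $x_0=0$ is singular, with $r_j$ and $A$ as in P2. Then
$$U_j(x)=\frac{U(r_jx)-U(0)-r_j\nabla U(0)\cdot x}{r_j^2}\longrightarrow\frac12\,x\cdot Mx,\qquad M=A-D^2Q(0).$$
The $U_j$ are uniformly semiconvex by P1, so their gradients also converge locally uniformly. Let $B$ be a closed ball on which $x\cdot Ax>0$. For large $j$ the ball $r_jB$ misses $K$, so \eqref{sign} gives $|\nabla\partial_\xi U_j|\ge c$ on $B$ for every unit vector $\xi$. Following a gradient line from the center, we see that the oscillation of $\partial_\xi U_j$ on $B$ is at least $c$ times the radius. Hence $M\xi\ne0$, and $M$ is invertible.

By the stability of the degree, $\nabla U_j(B(0,1))$ contains a neighborhood of $0$ for large $j$. Thus $-\nabla U(B(0,r_j))$, which lies in $\nabla Q(K)$, contains a neighborhood of $-\nabla U(0)=\nabla Q(0)$. Since $\nabla Q$ is continuous and injective, $0\in\inte K$, a contradiction.
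\end{proof}

\subsection{Approximation of convex fields}

\begin{lemma}\label{lem:approx}
For every convex field $Q$ there are $Q_j\in\QQ$ such that the supports $S_{\mu_{Q_j}}$ converge in the Hausdorff metric to a compact set $Z$ with
$$S_{\mu_Q}\subset Z\subset\{U^{\mu_Q}+Q\le F_Q\}.$$
\end{lemma}

\begin{proof}
By convexity, $Q\ge c|x|-C$ with $0<c<1$. The functions $\tilde Q_j(x)=\inf_z(Q(z)+j|x-z|)$ are convex and $j$-Lipschitz, obey the same lower bound, and increase to $Q$. Mollifying at scale $j^{-2}$ with an even kernel and adding $|x|^2/j$, we obtain $Q_j\in\QQ$ with
$$\tilde Q_j\le Q_j\le\tilde Q_j+(1+|x|^2)/j .$$
Let $\mu_j=\mu_{Q_j}$. Comparison with $\mu_Q$ gives $\limsup I_{Q_j}(\mu_j)\le I_Q(\mu_Q)$. So the $F_{Q_j}$ are bounded, and by \eqref{F2} the supports lie in a fixed ball. Along a subsequence, $\mu_j\to\mu$ weakly and $S_{\mu_j}\to Z\supset S_\mu$. We have $I(\mu)\le\liminf I(\mu_j)$ and, by the monotonicity of $\tilde Q_j$, $\int Q\,d\mu\le\liminf\int Q_j\,d\mu_j$. Hence $\mu=\mu_Q$, both sequences converge to these lower bounds, and $F_{Q_j}\to F_Q$. Finally, if $x_j\in S_{\mu_j}$ and $x_j\to x$, the principle of descent gives
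$$U^{\mu_Q}(x)+Q(x)\le\liminf\,(U^{\mu_j}(x_j)+Q_j(x_j))\le F_Q ,$$
which is the second inclusion.
\end{proof}

\section{Two particular external fields}\label{examples}

\subsection{A quadratic field}

The following example is the starting point of our deformation. The equilibrium measure is well known; we need its Hessian in all of $E$, which we read off from the classical formula for potentials of ellipsoids.

\begin{lemma}\label{lem:quad}
There is $k>0$ such that, for $Q_0(x)=k|x|^2$, the set $K$ is the closed unit ball $\overline B$ of $\R^d$, $\partial K$ is regular, and $\ell>0$ in $E\setminus K$.
\end{lemma}

\begin{proof}
For $\sigma>0$ let
$$f(\sigma,X)=1-\frac{|x|^2}{1+\sigma}-\frac{y^2}{\sigma},\qquad\omega(\sigma)=\frac{\sigma^{\beta-1}}{(1+\sigma)^{d/2}},\qquad V(X)=\int_0^{+\infty}f_+\,\omega\,d\sigma .$$
The function $V$ is continuous and tends to $0$ at infinity. For $X\notin\overline B$, $f$ increases with $\sigma$ and has one positive zero $\sigma_0(X)$. Differentiating twice, we get
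\begin{equation}\label{ellipsoid}
D^2V=\int_{\sigma_0}^{+\infty}D^2f\,\omega\,d\sigma+\omega\,\frac{\nabla f\otimes\nabla f}{f_\sigma}\bigg|_{\sigma=\sigma_0}.
\end{equation}
This is a negative definite matrix plus one of rank one, so $\lambda_2(D^2V)<0$. From $Lf=4\omega'/\omega$ and $|\nabla f|^2=4f_\sigma$ we also get $LV=0$ off $\overline B$.

If $\alpha=2$, then $V$ is $C^1$ and $-\Delta V$ is a positive constant in the ball. If $\alpha\le1$, then as $y\to0^+$,
$$-y^aV_y=2y^{2-2\beta}\int_{\sigma_0}^{+\infty}\frac\omega\sigma\,d\sigma\longrightarrow\frac{2}{1-\beta}\,(1-|x|^2)_+^{1-\beta},$$
boundedly, because $y^2/\sigma_0=1-|x|^2/(1+\sigma_0)$. In both cases (by \cite{CS} in the second), $V$ is a positive multiple of $U^\mu$, where $\mu$ is the probability measure on $\overline B$ with density proportional to $(1-|x|^2)^{1-\beta}$.

On $\R^d$, the integral $\int_0^{+\infty}f\omega\,d\sigma$ has the form $c_3-c_4|x|^2$ with $c_4>0$, and it equals $V$ on $\overline B$. For $|x|>1$ we have $\sigma_0=|x|^2-1$ and
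$$V-c_3+c_4|x|^2=\int_0^{\sigma_0}\frac{\sigma_0-\sigma}{1+\sigma}\,\omega\,d\sigma .$$
This is positive, and asymptotic to a positive multiple of $(|x|-1)^{1+\beta}$ as $|x|\to1$. So $\mu$ satisfies \eqref{F1}--\eqref{F2} for a suitable $k$, and all the assertions follow.
\end{proof}

\subsection{A field with a nonconvex support}\label{sec:poly}

Let $s=d-2$ and $Q(x)=|x_1|+\dots+|x_d|$. In each open orthant, $U^{\mu_Q}+Q-F_Q$ is superharmonic, nonnegative and unbounded, hence positive. So the set $Z$ of Lemma \ref{lem:approx} lies in the union of the coordinate hyperplanes. On the other hand, $S_{\mu_Q}$ is not a point and is invariant under permutations and sign changes of the coordinates, so its convex hull has interior points. Therefore neither $S_{\mu_Q}$ nor $Z$ is convex. Since Hausdorff limits of convex sets are convex, the smooth fields $Q_j\in\QQ$ of that lemma also have nonconvex supports for large $j$.

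\section{Proofs}\label{proofs}

\subsection{Proof of Theorem \ref{thm:smooth}}

Let $Q_0$ be the field of Lemma \ref{lem:quad} and $Q_1=Q$. With the notation of Section \ref{sec:obst}, let
$$\mathcal T=\{\tau\in[0,1]:\ \partial K_\tau\text{ is regular and }\ell_\tau>0\text{ in }E\setminus K_\tau\}.$$
We know that $0\in\mathcal T$.

\emph{The set $\mathcal T$ is open.} Let $\tau_0\in\mathcal T$ and let $\tau$ be close to $\tau_0$. By Lemma \ref{lem:stab}, $\partial K_\tau$ is regular. By Lemma \ref{lem:edge}, $\ell_\tau>0$ within a fixed distance from $K_\tau$. Expanding the kernel, we have
\begin{equation}\label{infty}
\ell_\tau(X)=s|X|^{-s-2}+O(|X|^{-s-3}),\qquad|X|\to+\infty,
\end{equation}
uniformly in $\tau$, so $\ell_\tau>0$ outside a fixed ball. The remaining points lie in a fixed compact subset of $E\setminus K_{\tau_0}$, where $\ell_\tau\to\ell_{\tau_0}>0$ uniformly by \eqref{cont}.

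\emph{The set $\mathcal T$ is closed.} Let $\tau_j\in\mathcal T$ tend to $\tau$, and let $C_0$ be a common upper bound for the potentials. Lemma \ref{lem:edge} and Corollary \ref{cor:min}, with $\nu=\mu_{Q_{\tau_j}}/C_0$, give
$$\ell_{\tau_j}^\gamma\ge\kappa_0^\gamma\,U_{\tau_j}/C_0\qquad\text{in }E\setminus K_{\tau_j}.$$
Here Lemma \ref{lem:edge} is used for each $j$ separately, and the constants do not depend on the smoothness of $\partial K_{\tau_j}$. By \eqref{cont}, which does not require regularity, all limit points of the sets $K_{\tau_j}$ lie in $K_\tau$. So the inequality passes to the limit in $E\setminus K_\tau$. Thus $\ell_\tau$ has a positive lower bound on every bounded subset of $E\setminus K_\tau$. Lemma \ref{lem:degree} gives \eqref{image} for $U_\tau$, and Lemma \ref{lem:nosing} shows that $\partial K_\tau$ is regular.

Hence $\mathcal T=[0,1]$. By Lemma \ref{lem:stab} the diffeomorphism type of $K_\tau$ is locally constant. So $K=K_1$ has a smooth boundary and is diffeomorphic to the ball $K_0$.

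We turn to the density. If $\alpha=2$, then $U\in C^{1,1}$, and $\mu_Q$ is a constant multiple of $\Delta Q\,\mathbf 1_K\,dx$. If $\alpha\le1$, then $1+\beta>\alpha$, so by P1 the density $\mu_Q'=c(-\Delta)^\beta U$ is continuous in $\R^d$. It vanishes outside $\inte K$, and
$$(-\Delta)^{1-\beta}\mu_Q'=-c\,\Delta_xU=c\,\Delta Q\qquad\text{in }\inte K .$$
The right-hand side is smooth and lies between two positive constants. Comparison with the standard barriers for interior and exterior tangent balls \cite[Section 2]{RS} gives $C^{-1}\delta^{1-\beta}\le\mu_Q'\le C\delta^{1-\beta}$.

In both cases $S=K$, which proves (i). Together with \eqref{expand}, we get (ii). Assertion (iii) follows from \eqref{sign} and Lemma \ref{lem:degree}, since $-\nabla U=\nabla Q$ on $K$.

For (iv), let $\nu$ be $\cp(S)$ times the unweighted equilibrium measure of $S$, so that $U^\nu\le1$ by the maximum principle \cite{La}. By Lemma \ref{lem:edge} and Corollary \ref{cor:min}, $\ell^\gamma\ge\kappa^\gamma U^\nu$. Multiplying by $|X|^s$ and using \eqref{infty}, we get $s^\gamma\ge\kappa^\gamma\cp(S)$ as $|X|\to+\infty$. \qed

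\subsection{Proof of Theorem \ref{thm:conn}}

Write $\mu=\mu_Q$, $S=S_{\mu_Q}$ and $F=F_Q$. The limit set in Lemma \ref{lem:approx} may be larger than $S$, so we first reduce the mass. For $0<t<1$ let $\mu^t=t\mu_{Q/t}$ and $F^t=tF_{Q/t}$. A Hausdorff limit of connected compact sets is connected. Thus Theorem \ref{thm:smooth} and Lemma \ref{lem:approx}, applied to $Q/t$, give a connected set $Z^t$ with
\begin{equation}\label{Zt}
S_{\mu^t}\subset Z^t\subset\{U^{\mu^t}+Q\le F^t\}.
\end{equation}
The potentials of $\mu$ and $\mu^t$ are bounded, by \eqref{F2} and the maximum principle. The Frostman inequalities show that
\begin{equation}\label{dom}
U^\mu\le U^{\mu^t}+F-F^t
\end{equation}
holds $\mu$-a.e., and that the reverse inequality holds $\mu^t$-a.e. If $F<F^t$, the domination principle \cite[Theorems 1.27 and 1.29]{La} would give $U^\mu\le U^{\mu^t}$ everywhere, which is false near infinity. So $F\ge F^t$, and by the same principle \eqref{dom} holds everywhere. The measure $\mu^t$ is carried by the set where equality holds. By the theorem of de La Vall\'ee Poussin and its Riesz version \cite[Theorems 3.1 and 3.2]{DOSW}, $\mu^t\le\mu$ on that set. Hence $\sigma=\mu-\mu^t$ is a positive measure on $S$, of mass $1-t$.

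Next we observe that
\begin{equation}\label{every}
U^\mu(x)+Q(x)\ge F\qquad\text{for every }x\notin S .
\end{equation}
Indeed, let $Y$ be a compact set of positive capacity on which $Q$ is bounded. If \eqref{every} failed at $x$, then the convexity of $Q$ and the continuity of $U^\mu$ at $x$ would make \eqref{F1} fail on $(1-\eps)x+\eps Y$ for small $\eps$. This set has positive capacity.

Let $x\in Z^t\setminus S$. By \eqref{Zt}, \eqref{dom} and \eqref{every}, $U^\sigma$ attains its maximum over $\R^d$ at $x$. If $\alpha\le1$ this is impossible, since $\Delta_xU^\sigma>0$ off $S$. If $\alpha=2$, then $U^\sigma$ is a positive constant on the component of $\R^d\setminus S$ containing $x$, and this component must be bounded. So $Z^t\subset\widehat S$, where $\widehat S=S$ for $\alpha\le1$, and $\widehat S$ is the union of $S$ and the bounded components of its complement for $\alpha=2$.

We claim that, for $\alpha=2$, every such component $G$ is convex. Let $\omega_x$ be the harmonic measure of $G$ at $x\in G$. It is carried by $S$ and has barycenter $x$. Its potential equals $|x-\cdot|^{-s}$ q.e.\ outside $G$, hence $\mu$-a.e. By Fubini's theorem, Jensen's inequality and \eqref{F2},
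$$U^\mu(x)+Q(x)\le\int(U^\mu+Q)\,d\omega_x\le F .$$
In view of \eqref{every}, $Q=F-U^\mu$ in $G$. Being harmonic and convex there, $Q$ coincides in $G$ with an affine function $q$. Then $Q\ge q$ everywhere, and $G'=\inte\{Q\le q\}$ is convex. In $G'$ the function $U^\mu+q-F$ is superharmonic and nonnegative, and it vanishes on $G$. So it vanishes identically, $\mu(G')=0$, and $G=G'$. In particular $\partial G$ is a connected subset of $S$.

Suppose now that $S$ is the union of two disjoint nonempty compact sets $S_1$ and $S_2$. If $\alpha=2$, add to $S_i$ the bounded components whose boundary lies in $S_i$. The resulting sets are still closed, because a segment leaving such a component meets $S_i$. In all cases, $\widehat S$ is split into two disjoint closed sets containing $S_1$ and $S_2$. As $\mu(S_i)>0$ and $\mu^t(S_i)\ge\mu(S_i)-(1-t)$, the connected set $Z^t\subset\widehat S$ meets both of them when $t$ is close to $1$. This is a contradiction. \qed

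\subsection{Proof of Theorem \ref{thm:LS}}

Here $\alpha=2$. Put $Q=-\psi$, $u=U-\psi$, $K=\{u=0\}$, and $\ell=-\lambda_2(D^2U)$ in $\Omega\setminus K$, where $U$ is harmonic. We have $0<U\le M$, where $M=\max\psi$. Proposition \ref{prop:super} applies to $U$. Properties P1--P4 and Lemmas \ref{lem:stab}, \ref{lem:edge} and \ref{lem:nosing} also remain valid near $K$. Indeed, for $\alpha=2$ they only use the equation $\Delta u=\Delta Q\,\mathbf 1_{\{u>0\}}$, with $u\ge0$, and the locally uniform continuity of $u$ with respect to the parameter. In the families below, this continuity follows from the comparison principle.

Assume first that $\partial\Omega$ is smooth with positive principal curvatures, and that $\psi$ is smooth, with negative definite Hessian, in a neighborhood of $\overline\Omega$ and negative on $\partial\Omega$. Place the maximum point of $\psi$ at $0$. Choose $k$ so large that $\psi_0=M-k|x|^2\le\psi$ in $\Omega$, and an open ball $B$ centered at $0$ with $\{\psi_0\ge0\}\subset B\subset\Omega$. We join $(B,\psi_0)$ to $(\Omega,\psi_0)$ by Minkowski combinations of the domains, and then to $(\Omega,\psi)$ by convex combinations of the obstacles. Denote this path by $(\Omega_\tau,\psi_\tau)$, and fix $\kappa_0>0$ with $D^2\psi_\tau\le-\kappa_0I$. Let $\mathcal T$ be the set of $\tau$ such that $\partial K_\tau$ is regular and $\ell_\tau>0$ in $\Omega_\tau\setminus K_\tau$.

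For $(B,\psi_0)$, the set $K$ is a ball and $U=c|x|^{2-d}-c'$ outside it, with $c>0$. So $\mathcal T$ is not empty.

The functions $U_\tau$ are harmonic in a fixed collar of $\partial\Omega_\tau$ and vanish on $\partial\Omega_\tau$. By Schauder estimates they vary continuously in $C^2$ there, up to the boundary. On a tangent hyperplane of $\partial\Omega_\tau$, the form $D^2U_\tau$ equals $-|\nabla U_\tau|$ times the second fundamental form, so it is negative definite by Hopf's lemma. Thus $\ell_\tau>0$ near $\partial\Omega_\tau$, uniformly in $\tau$. This replaces \eqref{infty}, and $\mathcal T$ is open as before.

Let $\tau\in\mathcal T$. The proof of Corollary \ref{cor:min}, with $U_\tau/M$ in place of $U^\nu$, gives
\begin{equation}\label{green1}
\ell_\tau^\gamma\ge\kappa_0^\gamma\,U_\tau/M\qquad\text{in }\Omega_\tau\setminus K_\tau .
\end{equation}
On $\partial\Omega_\tau$ we have $-\nabla U_\tau=|\nabla U_\tau|\,n$, where the outer normal $n$ is an orientation preserving diffeomorphism onto the unit sphere. So this map parametrizes, with positive orientation, the boundary $\Gamma$ of a star-shaped domain, and the degree of $-\nabla U_\tau$ at any $p\notin\Gamma$ is $0$ or $1$. If moreover $p\notin\nabla Q_\tau(K_\tau)$, every preimage of $p$ counts $-1$ by \eqref{sign}, so there is none. Since the image of $\Omega_\tau\setminus K_\tau$ is open and $\Gamma$ has no interior,
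\begin{equation}\label{green2}
-\nabla U_\tau(\Omega_\tau)\subset\nabla Q_\tau(K_\tau).
\end{equation}
Both \eqref{green1} and \eqref{green2} are preserved under local $C^1$ convergence of the solutions. By Lemma \ref{lem:nosing}, $\mathcal T$ is closed. So $\mathcal T$ is the whole interval, and Lemma \ref{lem:stab} gives the result.

In the general case, exhaust $\Omega$ by relatively compact smooth domains with positive principal curvatures that contain $\{\psi\ge0\}$. The corresponding solutions converge to $U$ locally in $C^1$. They satisfy \eqref{green1} and \eqref{green2}, where $\kappa_0$ need only be a lower bound for $-D^2\psi$ on $\{\psi\ge0\}$. Passing to the limit, we see from Lemma \ref{lem:nosing} that $\partial K$ is regular. Lemma \ref{lem:stab}, applied to this sequence, shows that $\partial K$ is smooth and that $K$ is diffeomorphic to a closed ball. \qed

\end{document}
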